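\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\BM}{\mathbb M}
\newcommand{\BT}{\mathbb T}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CS}{\mathcal S}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\Fl}{\mathscr F\!\ell}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Adm}{\mathrm{Adm}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\HT}{\pi_{\mathrm{HT}}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\tube}[1]{\mathopen]#1\mathclose[}

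\begin{document}

\title[Potentially good and semi-stable reductions]{Potentially good and semi-stable reductions of Shimura varieties of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask when a Shimura variety of Hodge type has a smooth or a semi-stable model at $p$, with no restriction on the level or on the construction of the model. For split groups and $p\geq 7$, we determine all levels of potentially good reduction, and we show that semi-stable reduction forces the level to be essentially parahoric. We prove partial extensions to other groups, and give an exceptional case of potentially good reduction for $p=3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Modular curves have good reduction at $p$ for levels prime to $p$ and semi-stable reduction for $\Gamma_0(p)$. Their stable models have been computed for many other levels, comp.~\cite{EP}. He, Pappas and Rapoport \cite{HPR} asked for the corresponding picture for general Shimura varieties, and they distinguished two problems. One concerns a particular model at parahoric level, and comes down to a question about local models. They solve it under tameness hypotheses: the local model is smooth exactly in the hyperspecial and the \emph{exotic} cases, and is otherwise semi-stable only in six families. The other problem, which they leave open, is whether the Shimura variety has \emph{any} smooth or semi-stable model. The later work known to us constructs models \cite{KPZ, DHKZ, YZZ} or studies the smoothness of local models \cite{HR}, and gives no obstruction to the existence of other models.

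This paper is about the second problem. We allow all levels at $p$ and, for good reduction, all finite extensions of the base field. The two problems have different answers in general. For instance, a Hilbert modular variety at a ramified prime has a singular local model, but has a smooth splitting model after a ramified base change \cite{PR05}.

Let $({\bf G},{\bf X})$ be a Shimura datum of Hodge type, let $G={\bf G}_{\BQ_p}$, let $\{\mu\}$ be its class of minuscule cocharacters and let $E$ be the local reflex field. For an open compact subgroup $K\subset G(\BQ_p)$, let $\Sh_K$ be the Shimura variety over $E$ of level $KK^p$, with $K^p$ sufficiently small. A \emph{model} is required to contain the reductions of exactly those points whose abelian variety has potentially good reduction, cf.~Definition \ref{model}. If $\Sh_K$ is proper, this means that the model is proper.

Let $G^a$ be the product of those simple factors of $G_{\rm ad}$ on which $\mu$ is non-trivial, and let $G^{\scn}$ be its simply connected cover. For a point $x$ in the building of $G^a$, let $K_x^{\scn}\subset G(\BQ_p)$ be the image of the stabilizer of $x$ in $G^{\scn}(\BQ_p)$. Our first main result is the following.

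\begin{theorem}\label{main1}
Assume that $G^a$ is split and that $p\geq 7$. Then $\Sh_K$ has potentially good reduction if and only if $K\supset K_x^{\scn}$ for a hyperspecial vertex $x$.
\end{theorem}

For a Siegel modular variety, the condition is that $K$ contain a conjugate of ${\rm Sp}_{2g}(\BZ_p)$.

Most of the proof applies to quasi-split groups, however ramified. Let $K_x^+\subset K_x^{\scn}$ be the subgroup generated by the unipotent elements. It is the image of the subgroup of the stabilizer generated by its pro-$p$ subgroups. Hence it has index prime to $p$, and it equals $K^{\scn}_x$ when the reductive quotient of $G^{\scn}$ at $x$ is semisimple and simply connected. This is so in the hyperspecial and exotic cases. We call a factor of $G^a$ \emph{odd ramified} if it is a Weil restriction of a ramified projective unitary group in an odd number of variables, and we consider the hypothesis
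\begin{equation}\tag{P}\label{P}
p\geq 7,\ \text{ and } p\geq 13 \text{ if $G^a$ has an odd ramified factor.}
\end{equation}

\begin{theorem}\label{main2}
Assume that $G^a$ is quasi-split and that \eqref{P} holds. Let $x$ be a point fixed by $K$.

a) If $\Sh_K$ has potentially good reduction, then $x$ is a vertex and $K\supset K_x^+$.

b) If $x$ is a vertex, $K\supset K_x^+$, and $\Sh_{K_1}$ has potentially good reduction for some $K_1\supset K$, then so does $\Sh_K$.
\end{theorem}

In particular, if $x$ is hyperspecial or exotic, then $\Sh_K$ has potentially good reduction if and only if $K\supset K_x^{\scn}$. Our next result concerns semi-stable reduction.

\begin{theorem}\label{main3}
Assume that $G^a$ is quasi-split and that $p>6[E:\BQ_p]$. Assume that, over an unramified extension of $E$, the variety $\Sh_K$ has a semi-stable model, or merely a regular model with reduced special fiber. Then $K\supset K_x^+$ for a point $x$ of an alcove. If $G$ is split, then $K\supset K_x^{\scn}$. If $G={\rm GSp}_{2g}$, then $K$ is a parahoric subgroup.
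\end{theorem}

When the base field has small ramification, we can dispense with quasi-splitness, and we recover exactly the list of \cite[Thm.~1.2]{HPR}. In the statement, $\epsilon(I_L)$ is the image of the units of $L$ under the reflex norm of $\mu$ (\S\ref{notation}), formed in a torus whose apartment contains $x$.

\begin{theorem}\label{main4}
Assume \eqref{P}, and that the simple factors of $G^a\otimes\breve\BQ_p$ are absolutely simple. Let $L/E$ be finite, of absolute ramification index $e\leq p-1$, with $e=2$ if $G^a$ has an odd ramified factor. Then $\Sh_K$ has good reduction over $L$ if and only if $K\supset K_x^{\scn}\cdot\epsilon(I_L)$ for a point $x$ which is hyperspecial or of exotic good reduction type in each factor.
\end{theorem}

Some hypothesis on $p$ is necessary, even for Shimura curves.

\begin{proposition}\label{icosa}
Let $p=3$ and let $\Sh_K$ be a compact unitary Shimura curve as in \cite{Ca}, with $G=\mathbb G_m\times{\rm Res}_{\BQ_9/\BQ_3}{\rm GL}_2$. Let $K$ be the product of $\BZ_3^\times$ and the preimage in ${\rm GL}_2(\BZ_9)$ of the binary icosahedral group ${\rm SL}_2(\BF_5)\subset{\rm SL}_2(\BF_9)$. Then $\Sh_K$ has potentially good reduction.
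\end{proposition}

These results fall short of a classification in all cases. If $G^a$ is quasi-split but not split, Theorem \ref{main2} reduces potentially good reduction to finitely many conjugacy classes of vertices, and we do not decide all of them when the base field is highly ramified. For other groups we only have Theorem \ref{main4}. We do not know what happens for $p=5$, and we do not determine which parahoric levels admit a semi-stable model.

The main idea is to normalize a hypothetical smooth model in the tower of all levels at $p$. Each irreducible component of the resulting special fiber has a Hodge--Tate period, which is given by a rational Borel subgroup. The components through a point are permuted transitively by a group generated by inertia subgroups. Moving this information around by Hecke operators, we obtain a transitivity property of $K$ on the spherical building, which is then analyzed by group theory. The non-special vertices that survive are excluded by weights.

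The lay-out of the paper is as follows. Section \ref{s:models} recalls what we need about models. Section \ref{s:HT} studies Hodge--Tate periods on regular models. In Section \ref{s:trans} we show that good reduction implies the transitivity condition, and Section \ref{s:groups} contains the group theory. The results above are proved in Sections \ref{s:proof23}--\ref{s:icosa}.

\smallskip

\noindent{\bf Notation:} We write $k=\overline{\BF}_p$, and $\CY_s$ for the geometric special fiber of $\CY$. We let $G'$ be the identity component of the preimage of $G^a$ in $G$. Borel and parabolic subgroups are defined over $\BQ_p$ and, unless stated otherwise, are subgroups of $G'$. For a compact $p$-adic group $J$, we denote by $J^+$ the open subgroup generated by its pro-$p$ subgroups. Outside Section \ref{s:icosa} we assume $p\geq7$.

\section{Shimura varieties and their models}\label{s:models}

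Let $\CA$ be the abelian scheme on $\Sh_K$ given by a Hodge embedding $G\subset{\rm GSp}(V)$.

\begin{definition}\label{model}
Let $L/E$ be finite. A \emph{model} of $\Sh_K$ over $L$ is a normal, flat, separated $O_L$-scheme $\CY$ of finite type with generic fiber $\Sh_K\otimes L$, with the following property. For $L'/L$ finite, a point $y\in\Sh_K(L')$ extends to $\CY(O_{L'})$ if and only if $\CA_y$ has potentially good reduction. We say that $\Sh_K$ has \emph{good reduction} over $L$ if it has a smooth model over $L$, and \emph{potentially good reduction} if this holds for some $L$.
\end{definition}

The condition on $\CA_y$ defines the potentially good reduction locus of \cite{IM}. By the N\'eron--Ogg--Shafarevich criterion, it is independent of the Hodge embedding and invariant under Hecke correspondences.

\begin{lemma}\label{graph}
Let $\CY_i$ be models of $\Sh_{K_i}$ over $L$, for $i=1,2$, and let $\Sh_K\to\Sh_{K_i}$ be induced by elements of $G(\BQ_p)$. Then the normalization $\CZ$ of $\CY_1\times\CY_2$ in $\Sh_K\otimes L$ is proper over both factors.
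\end{lemma}

\begin{proof}
Choose a compactification of $\CZ\to\CY_1$ in which $\CZ$ is dense. A closed point of the boundary lies in the special fiber, and is the reduction of some $z\in\Sh_K(L')$. The image of $z$ extends to $\CY_1$, hence also to $\CY_2$. Therefore $z$ extends to $\CZ$, contradicting separatedness.
\end{proof}

Let $x$ be fixed by $K$, and lift it to a $K$-fixed point of the extended building of $G$. Let $\hat K\supset K$ be the stabilizer of this point and $K^\circ\subset\hat K$ the parahoric subgroup. Let $\BM$ be the corresponding local model, which only depends on $(G^a,\mu,x)$ up to base change. Let ${}^x\!\Adm$ be the set of $\mu$-admissible elements $w$ of the Iwahori--Weyl group that are minimal in $W_xw$. We use the following known results.

\begin{theorem}\label{known}
There are models $\hat\CS$ of $\Sh_{\hat K}$ and $\CS$ of $\Sh_{K^\circ}$ over $E$ with the following properties.

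a) {\rm(\cite{PR24, DHKZ})} For a suitable Hodge embedding, $\hat\CS$ is the normalization of a Siegel moduli scheme in $\Sh_{\hat K}$. The map $\CS\to\hat\CS$ is finite \'etale. The tube of a closed point, with its $G(\BQ_p)$-torsor, is isomorphic to a tube in a local Shimura variety.

b) {\rm(\cite[\S1.1]{KPZ}, \cite{DY})} There is a local model diagram linking $\CS$ and $\BM$, for the parahoric group scheme of $G_{\rm ad}$. In particular, $\CS$ is \'etale locally isomorphic to $\BM$ and has reduced special fiber.

c) {\rm(\cite[Cor.~4.1.11]{Ma})} The geometric generic and special fibers of $\hat\CS$ have the same set of connected components.

d) {\rm(\cite[Thm.~1]{KMS}, \cite{GLX, DHKZ})} Let $[b]\in B(G,\mu)$. If $[b]$ is basic or $G^a$ is quasi-split, the Newton stratum of $[b]$ is non-empty. It then meets every Kottwitz--Rapoport stratum whose double coset meets $[b]$.

e) {\rm(\cite[\S6]{HeR}, \cite{SYZ, MW})} $\CS_s$ is the union of the EKOR strata $\CS_w$, for $w\in{}^x\!\Adm$, and $\dim\CS_w\leq\ell(w)$. The stratum $\CS_w$ lies in the Kottwitz--Rapoport stratum of $w$. The Newton point $\nu$ satisfies $\langle2\rho,\nu\rangle\leq\ell(w)$ on $\CS_w$, with equality if $w$ is $\sigma$-straight.\qed
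\end{theorem}

\section{Hodge--Tate periods on regular models}\label{s:HT}

\subsection{Notation}\label{notation}
In this section $G^a$ is quasi-split and $\CY$ is a regular model of $\Sh_K$ with reduced special fiber. We pass to the completed maximal unramified extension of the base field. We still call it $L$, and we denote its absolute Galois group by $I_L$.

Let $\tilde\CY$ be the normalization of $\CY$ in the $K$-torsor $\varprojlim_{K'}\Sh_{K'}\otimes L$. A \emph{classical point} is an element of $\tilde\CY(O_{\bar L})$. The group $G(\BQ_p)$ acts on the set of classical points. Let $\Omega$ be the profinite set of generic points of $\tilde\CY_s$. For a closed point $y\in\tilde\CY_s$, let $\tube y$ be the set of classical points reducing to $y$, let $\Omega(y)\subset\Omega$ be the set of generizations of $y$, and let $K_y\subset K$ be the stabilizer of $y$. If $R_y$ is the henselian local ring of $\CY$ at the image of $y$, then $K_y$ is the image of $\pi_1(\Spec R_y[1/p])$ in $K$.

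We normalize $\{\mu\}$ as the class of the Hodge--Tate cocharacters, and let $\Fl$ be the associated flag variety over $E$. The period map $\HT$ from the perfectoid Shimura variety to $\Fl$ is $G(\BQ_p)$-equivariant and invariant under Hecke operators away from $p$. It pulls back an ample bundle $\CO(1)$ to the Hodge line bundle \cite[\S2]{CS}. Classical points and elements of $\Omega$ define points of the perfectoid Shimura variety, and so have periods.

A geometric point $z$ of $\Fl$ defines a modification $\CE_z$, at $\infty$, of the trivial $G$-bundle on the Fargues--Fontaine curve. If $z$ is the translate by $g\in G(B^+_{\rm dR})$ of the filtration of $\mu$, then $\CE_z(W)$ has completed stalk $g\mu(\xi)^{-1}(W\otimes B_{\rm dR}^+)$, for each representation $W$. The class of $\CE_z$ lies in $B(G,\mu)$. At a period, it is the class of the isocrystal of the reduction \cite[\S\S3.5, 4.2]{CS}, \cite{PR24}.

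A Borel subgroup $B$ has a unique fixed point $z_B\in\Fl(E)$. We call these points \emph{ordinary}. For a parabolic subgroup $Q$, let $\Fl_Q$ be the closed $Q$-orbit, and put $\Pi_Q=\{z_B\mid B\subset Q\}$. Every ordinary point $z_{B'}\in\Fl_Q$ lies in $\Pi_Q$, because it is fixed by the Borel subgroup $(B'\cap Q)R_u(Q)$.

We identify the quotients $B/R_u(B)$ with a single torus $\BT$. The dominant representative $\mu\in X_*(\BT)$ is defined over $E$ and gives the reflex norm $N_\mu:E^\times\to\BT(\BQ_p)$. Its composite with the Lubin--Tate character is the crystalline character
\[
\epsilon: I_L\to O_E^\times\to\BT(\BQ_p)
\]
with Hodge--Tate cocharacter $\mu$.

\subsection{Periods on tubes}
The first lemma uses an argument going back to Grothendieck, comp.~its use for discs in \cite{OSZ}.

\begin{lemma}\label{newton}
Let $\CZ\to\CY\times\hat\CS$ be as in Lemma \ref{graph}. The Newton point is constant on the fibers of $\CZ_s\to\CY_s$ over closed points.
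\end{lemma}

\begin{proof}
The map $\CZ\to\CY$ is an isomorphism in codimension one and has connected fibers. By purity, $T_\ell\CA$ extends to $\CY$, for $\ell\neq p$. It is therefore geometrically constant on a fiber. The fiber is defined over a finite field, and all its points over a given finite field have the same characteristic polynomial of Frobenius. Hence the Newton polygon of $\CA$ is constant on it. Comparable Newton points with the same image in ${\rm GL}(V)$ are equal, so semicontinuity gives the claim.
\end{proof}

Fix a parabolic subgroup $Q$. Let $W$ be the representation of $G^a$ whose highest weight $\varpi$ is the sum of the roots in $R_u(Q)$, and put $m=\langle\varpi,\mu\rangle$. Each conjugate $Q'$ of $Q$ stabilizes a highest weight line $W_{Q'}\subset W$. Since $\CE_z(W)\subset W\otimes\CO(m\infty)$, we can define a $\BQ_p$-subspace
\[
W(z)={\rm Hom}\big(\CO(m\infty),\CE_z(W)\big)\subset W .
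\]
Its dimension only depends on the class of $\CE_z$. The next lemma is a form of the Hodge--Newton decomposition of Katz \cite{Ka}.

\begin{lemma}\label{HN}
a) We have $z\in\Fl_{Q'}$ if and only if $W_{Q'}\subset W(z)$.

b) If $W(z)\neq0$, then $z\in\Fl_{Q'}$ for some conjugate $Q'$ of $Q$.

c) On an open subspace of the perfectoid Shimura variety on which the Newton polygon of $\CA$ is constant, $u\mapsto W(\HT(u))$ is a continuous map to the profinite set of subspaces of $W$.
\end{lemma}

\begin{proof}
a) By the Bruhat decomposition, $z$ is a $Q'$-translate of the filtration of a Weyl conjugate $w\mu$. Then $\CE_z(W)$ meets the line $W_{Q'}$ in $W_{Q'}\otimes\CO(\langle\varpi,w\mu\rangle\infty)$. We have $\langle\varpi,w\mu\rangle=m$ exactly when $w\mu$ is conjugate to $\mu$ under the Levi subgroup of $Q'$.

b) The bundle $W(z)\otimes\CO(m\infty)$ is the first step of the Harder--Narasimhan filtration, which is a tensor filtration. Taking the fiber at a point other than $\infty$, we see that the stabilizer of $W(z)$ is parabolic. It is defined over $\BQ_p$, so it contains a Borel subgroup, whose highest weight line lies in $W(z)$.

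c) The bundle $\CE(V)$ has a relative Harder--Narasimhan filtration \cite[Thm.~II.2.19]{FS}. So do its tensor constructions and their direct summands, in particular $\CE(W)$. The part of slope $m$, twisted by $\CO(-m\infty)$, comes from a $\BQ_p$-local system \cite[Cor.~II.2.20]{FS}. This is a sub-local system of the constant system $W$, with fibers $W(\HT(u))$.
\end{proof}

\begin{proposition}\label{tubes}
Let $y\in\tilde\CY_s$ be a closed point.

a) The sets $\HT(\tube y)$ and $\HT(\Omega(y))$ have the same Zariski closure in $\Fl_L$.

b) If one point of $\tube y$ has its period in $\Fl_Q$, then so do all points of $\tube y$ and of $\Omega(y)$.

c) If these periods equal $z_B$, then $K_y\subset B(\BQ_p)$, and its image in $\BT(\BQ_p)$ is $\epsilon(I_L)$.
\end{proposition}

In the situation of c), we say that $y$ is \emph{ordinary}, with period $z_B$.

\begin{proof}
a) Since $\CY$ is regular, the Hodge bundle is trivial on the generic fiber of an affine neighborhood of the image of $y$. Let $R$ be the $p$-adic completion of its coordinate ring, which we may assume to be a domain. Let $\bar R$ be the normalization of $R$ in a universal cover of $\Spec R[1/p]$. Choose a map $\Spec\bar R\to\tilde\CY$ and a maximal ideal $\bar y$ over $y$. A section of $\CO(n)$ on $\Fl_L$ pulls back to an element $h$ of the perfectoid algebra $\widehat{\bar R}[1/p]$. We claim that the supremum of $|h|$ over the classical points reducing to $\bar y$ equals its supremum over the generic points of the special fiber specializing to $\bar y$.

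By approximation, we may assume $h\in R'[1/p]$ with $R'\subset\bar R$ normal and finite over $R$. By \cite[Prop.~7.3.6]{dJ}, the first supremum is $\leq1$ if and only if $h$ lies in the local ring of $R'$ at $\bar y$. By normality the same holds for the second. Applying this to the elements $h^i/p^j$ proves the claim. Thus a section vanishes on $\HT(\tube y)$ if and only if it vanishes on $\HT(\Omega(y))$.

b) By Lemma \ref{newton}, Lemma \ref{HN} c) applies over the tube of the image of $y$ in $\CY$. For $K'\subset K$ open, the tube of the image of $y$ at level $K'$ is connected, by normality \cite[Lem.~7.3.5]{dJ}. Hence the $K'$-orbit of $W(\HT(u))$ is independent of $u\in\tube y$. Letting $K'$ shrink, we see that $W(\HT(u))$ is constant. Now apply Lemma \ref{HN} a) and part a).

c) The group $K_y$ fixes $z_B$. So it lies in $P(\BQ_p)$, where $P\subset G$ is the intersection of the Galois conjugates of the stabilizer of $z_B$. The cocharacter $\mu$ and its Galois conjugates are central in the Levi quotient $M$ of $P$, and $\epsilon$ takes values in the center of $M$. Let $\varrho:\pi_1(\Spec R_y[1/p])\to M(\BQ_p)$ be the resulting homomorphism.

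At a closed point of $\Spec R_y[1/p]$, the Galois representation in $P(\BQ_p)$ is crystalline, and its Hodge--Tate cocharacter splits the filtration $z_B$. So this cocharacter maps to $\mu$ in $M$. At such a point $\varrho\epsilon^{-1}$ is therefore crystalline with all weights zero, hence trivial. A covering of a dense open subscheme of a regular excellent scheme is unramified if it is so along every curve \cite[Prop.~4.1]{KS}. As $R_y$ is strictly henselian, we get $\varrho=\epsilon$. Finally, $\pi_1(\Spec R_y[1/p])$ maps onto $I_L$, because the special fiber is reduced.
\end{proof}

\begin{lemma}\label{exist}
a) Every $z_B$ is the period of an ordinary point of $\tilde\CY_s$, and there are ordinary points over every connected component of $\CY_s$.

b) If $\dim\Fl_Q>0$, some classical point has its period in $\Fl_Q\setminus\Pi_Q$.
\end{lemma}

\begin{proof}
Let $z\in\Fl(\mathbb C_p)$. By Theorem \ref{known} d), some classical point has a period $z'$ with $\CE_{z'}\simeq\CE_z$. By Lemma \ref{HN}, for every parabolic $Q$, the point $z'$ lies in a translate of $\Fl_Q$ if and only if $z$ does. This applies in particular to Borel subgroups. Translating by $G(\BQ_p)$, we get b) and the first claim of a).

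Since ${\bf G}(\mathbb A_f)$ is transitive on geometric components, each component of $\Sh_{\hat K}\otimes\bar L$ contains a point of good reduction with ordinary period. By Theorem \ref{known} c), the same holds for each component of the generic fiber of the formal completion of $\hat\CS$. The generic fiber of the formal completion of $\CY$ is finite \'etale over that space. So each of its components maps onto a component, and the second claim follows.
\end{proof}

\section{Good reduction and the transitivity condition}\label{s:trans}

Let $\Delta_\mu$ be the set of relative simple roots which are restrictions of an absolute simple root not orthogonal to $\mu$. It meets every simple factor of $G^a$. Let $Q$ be a parabolic subgroup of type $\alpha\in\Delta_\mu$, i.e., with $\alpha$ as the only simple root of its Levi quotient. Then $B\mapsto z_B$ identifies the Borel subgroups of $Q$ with $\Pi_Q$, and $Q(\BQ_p)$ is doubly transitive on this set.

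\begin{definition}
The group $K$ satisfies the \emph{transitivity condition} if $(K\cap Q)^+$ acts transitively on $\Pi_Q$, for every $\alpha\in\Delta_\mu$ and every parabolic subgroup $Q$ of type $\alpha$.
\end{definition}

\begin{proposition}\label{transitive}
If $G^a$ is quasi-split and $\Sh_K$ has potentially good reduction, then $K$ satisfies the transitivity condition.
\end{proposition}

\begin{proof}
Let $\CY$ be a smooth model. Enlarge $L$ so that $\epsilon(I_L)$ is pro-$p$. The connected components of $\CY_s$ are irreducible. By Lemma \ref{exist} a), each $\eta\in\Omega$ specializes to an ordinary point. By Proposition \ref{tubes}, its period is ordinary, and its inertia group $I_\eta$ satisfies
\begin{equation}\label{inertia}
I_\eta\subset B(\BQ_p),\ \text{ with image in }\BT(\BQ_p)\text{ contained in }\epsilon(I_L),\ \text{ whenever }\HT(\eta)=z_B .
\end{equation}
In particular $I_\eta$ is pro-$p$. Let $\CY_s^0\subset\CY_s$ be a dense open subset along which $\CA$ extends, with locally constant Newton polygon. The tube of a component of $\CY^0_s$ is connected and contains the point defined by its generic point. Lemma \ref{HN}, for a Borel subgroup, shows that all closed points over $\CY_s^0$ are ordinary.

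Fix $Q$ of type $\alpha$. For a closed point $y$, the special fiber of $\Spec R_y$ is irreducible, so $K_y$ is transitive on $\Omega(y)$. By purity of the branch locus, $K_y$ is topologically generated by the $I_\eta$ with $\eta\in\Omega(y)$. Together with \eqref{inertia} and Proposition \ref{tubes} b), this gives:
\begin{equation}\label{local}
\parbox{0.8\textwidth}{if a point of $\tube y$ has its period in $\Fl_Q$, then $\HT(\Omega(y))$ is contained in a single $(K\cap Q)^+$-orbit in $\Pi_Q$.}
\end{equation}
By Lemma \ref{exist} b) and Proposition \ref{tubes} a), there is such a point $y$ for which $\Omega(y)$ contains points $\eta_1,\eta_2$ with distinct periods $z_1,z_2$. By double transitivity, it suffices to show that $gz_1$ and $gz_2$ lie in the same orbit, for every $g\in Q(\BQ_p)$.

Let $\CZ\to\CY\times\CY$ be attached by Lemma \ref{graph} to the Hecke correspondence of $g$, and let $\tilde\CZ$ be its normalization at infinite level. We obtain closed maps $p_1,p_2:\tilde\CZ\to\tilde\CY$ which extend the identity and $g$. The fiber $F=p_1^{-1}(y)$ is connected, by Zariski's main theorem at each finite level. Every closed point $c$ of $\tilde\CZ_s$ is the reduction of a classical point $u$. Indeed, this holds for $\CZ$ by flatness, and the Galois group is transitive on the fibers of $\tilde\CZ\to\CZ$. Then $u\in\tube{p_1(c)}$ and $gu\in\tube{p_2(c)}$. Hence \eqref{local} applies to $p_2(c)$ for every closed point $c\in F$.

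There are finitely many orbits $o\subset\Pi_Q$. For each of them let $Y_o\subset\tilde\CY_s$ be the set of specializations of the points $\eta\in\Omega$ with period in $o$. These $\eta$ form a closed subset of $\Omega$, so $Y_o$ is closed. By \eqref{local}, the closed sets $F\cap p_2^{-1}(Y_o)$ are disjoint and cover $F$. So only one of them is non-empty.

The map $p_1$ is an isomorphism at $\eta_i$. The closure $C_i$ of $\eta_i$ in $\tilde\CZ$ meets $F$. If $c\in C_i$ is closed and $p_1(c)$ lies over $\CY^0_s$, then $p_1(c)$ is ordinary with period $z_i$. So $p_2(c)$ is ordinary with period $gz_i$. Such points are dense in $C_i$, hence $p_2(C_i)\subset Y_{o_i}$, where $o_i$ is the orbit of $gz_i$. It follows that $o_1=o_2$.
\end{proof}

\section{Analysis of the transitivity condition}\label{s:groups}

In this section $G^a$ is quasi-split, and we write $K$ for $K\cap G'(\BQ_p)$. The relative root system $\Phi$, with Weyl group $W_0$, has components of type $A$, $B$, $C$, $D$ or $BC$, because the Shimura datum is of Hodge type. Let $\zeta\in\BZ_p^\times$ have order $p-1$.

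\subsection{Two lemmas on finite groups}
Let $q$ be a power of $p$. Let $\Gamma$ be ${\rm PGL}_2(q)$ or ${\rm PGU}_3(q)$, acting on its $q+1$, resp.~$q^3+1$, Borel subgroups, which we call points. Let $\Gamma^+$ be ${\rm PSL}_2(q)$, resp.~${\rm PSU}_3(q)$. Call an element \emph{useful} if it has a fixed point and its order is $p$ or a divisor $n\geq6$ of $p-1$.

\begin{lemma}\label{dickson}
If every point is fixed by a useful element of the subgroup $J\subset\Gamma$, then $J$ fixes a point or contains $\Gamma^+$.
\end{lemma}

\begin{proof}
A useful element fixes at most two points. So the normal subgroup of $J$ generated by the useful elements fixes at most one point, and we may replace $J$ by it. Suppose that $J$ fixes no point and does not contain $\Gamma^+$. Note that $\gcd(p-1,q+1)=2$.

Let $\Gamma={\rm PGL}_2(q)$. By Dickson \cite{Di}, $J$ is cyclic or dihedral of order prime to $p$, or one of $A_4,S_4,A_5$, or conjugate into ${\rm PGL}_2(q_0)$ for a proper subfield. The useful elements together fix at most two points, no points, or only points of $\mathbb P^1(\BF_{q_0})$, respectively. This is a contradiction.

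Let $\Gamma={\rm PGU}_3(q)$. Then $J\subset\Gamma^+$. Moreover $|J|>q^3+1\geq344$, since an element and its inverse have the same fixed points. By Mitchell \cite{Mi}, $J$ stabilizes a non-isotropic point, a triangle or a conic, or is defined over a proper subfield, or has order at most $216$, or is $A_6$. The order excludes conics, subfields and the groups of order at most $216$. The group $A_6$ has no useful elements. Neither has the stabilizer of a triangle: its elements have order $3$, or their squares lie in a torus of exponent dividing $q+1$ or $q^2-q+1$. Finally, suppose that $J$ fixes a non-isotropic point. Then the stabilizer of an isotropic point off the polar line has order dividing $q+1$, and so has no useful elements.
\end{proof}

The next lemma is a counting version of a familiar lifting of eigenvectors, comp.~\cite[\S2]{Bo}.

\begin{lemma}\label{eigen}
Let an abelian group $A$ of exponent dividing $p-1$ act on a finite $p$-group $R$. For $\chi:A\to\BZ_p^\times$, put $R(\chi)=\{r\mid a(r)=r^{\chi(a)}\text{ for all }a\}$. Then $|R(\chi)|=p^n$, where $n$ is the multiplicity of $\chi$ among the $A$-composition factors of $R$.
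\end{lemma}

\begin{proof}
The rule $a*r=a(r)^{1/\chi(a)}$ is an action on the set $R$, with fixed points $R(\chi)$. Let $Z$ be an $A$-stable central subgroup of order $p$. The fiber over a point of $(R/Z)(\chi)$ is a $Z$-torsor on which $A$ acts affinely. As $H^1(A,Z)=0$, it has $|Z(\chi)|$ fixed points. Now use induction.
\end{proof}

\subsection{Subgroups with many toral elements}
Let $x$ be fixed by $K$. For a torus $T$ whose apartment contains $x$, we have the groups $U_{\gamma,x}\supset U_{\gamma,x+}$ of Bruhat--Tits theory, for the non-divisible $\gamma\in\Phi$. Their quotient is denoted by $\bar U_\gamma$. The $U_{\gamma,x}$ generate $K_x^+$. We have $\bar U_\gamma\neq1$ if and only if $x$ lies on a wall of direction $\gamma$. In this case let $\bar\gamma\in\{\gamma,2\gamma\}$ be the smallest multiple which is a root of the reductive quotient at $x$.

Let $Q$ be a parabolic subgroup of semisimple rank one. The building of its Levi quotient is a tree whose ends are the Borel subgroups of $Q$. The projection of $x$ to this tree is fixed by $K\cap Q$. If it is a vertex, $K\cap Q$ acts on the adjacent edges through a subgroup $J_Q$ of a group $\Gamma$ as above.

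We call a $\BQ_p$-rational cocharacter $\nu$ of $\BT$ \emph{present} if $\nu(\zeta)$ lies in the image of $K\cap B$ for every Borel subgroup $B$. We put $c(\nu)=\max_{\gamma\in\Phi}|\langle\gamma,\nu\rangle|$. Each $K\cap B$ is an extension of an abelian group by a pro-$p$ group. So its maximal subgroups of order prime to $p$ are abelian and conjugate, and each lies in a maximal torus of $B$. Presence is unchanged if we intersect $K$ with the parahoric subgroup at $x$.

\begin{proposition}\label{toral}
Let $K$ lie in the parahoric subgroup at $x$. Let $\nu$ be present and non-trivial in each simple factor, with $2c(\nu)<p-1$. Then there is a torus $T$, with $x$ in its apartment, such that $K$ contains $w\nu(\zeta)$ for all $w\in W_0$, and $U_{\gamma,x+}$ for all $\gamma$.

Furthermore, let $\bar U_\gamma\neq1$, and let $Q$ be a parabolic subgroup with Levi subgroup generated by $T$ and $U_{\pm\gamma}$.

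a) If $J_Q\supset\bar U_\gamma$, then $K\supset U_{\gamma,x}$.

b) If $\zeta^{\langle\bar\gamma,w\nu\rangle}$ has order at least $6$ for some $w$, then $K$ contains $U_{\gamma,x}$ or $U_{-\gamma,x}$.
\end{proposition}

\begin{proof}
\emph{Step 1: all $w\nu$ are present.} Let $\beta$ be a simple root with $\langle\beta,\nu\rangle\neq0$. Given $B$, choose $t\in K\cap B$ of order prime to $p$ lifting $\nu(\zeta)$. In the parabolic subgroup of type $\beta$ containing $B$, it fixes exactly one other Borel subgroup $B'$. Some lift $t'\in K\cap B'$ of $\nu(\zeta)$ commutes with $t$, and hence fixes $B$. As an element of $B$, it lifts $s_\beta\nu(\zeta)$. So $s_\beta\nu$ is present, and we iterate.

Thus each $K\cap B$ contains a lift of the group generated by the $w\nu(\zeta)$. Fix $B$, such a lift $A$, and a torus $T$ with $A\subset T\subset B$. Since $W_0\nu$ spans modulo the center and $2c(\nu)<p-1$, the elements of $\Phi\cup\{0\}$ give distinct characters of $A$. In particular, the fixed points of $A$ in the building form the apartment of $T$ \cite[3.6.1]{Ti}, which therefore contains $x$.

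\emph{Step 2: a product decomposition.} Let $I^+$ be the pro-$p$ radical of the Iwahori subgroup of an alcove adjacent to $x$ in this apartment, and put $R=K\cap I^+$. We claim that, for any order of the factors,
\begin{equation}\label{product}
R=(R\cap T)\cdot\prod\nolimits_\gamma(R\cap U_\gamma).
\end{equation}
We may work modulo a Moy--Prasad subgroup contained in $K$. The analogous product map for $I^+$ is bijective. The composition factors of $I^+$ of type $\gamma$ or $2\gamma$ are those of $I^+\cap U_\gamma$, and the trivial ones are those of $I^+\cap T$. By Lemma \ref{eigen}, $I^+(\gamma)$ and $I^+(2\gamma)$ lie in $U_\gamma$, and $I^+(0)$ lies in $T$. By the same lemma, each character then has the same multiplicity in $R$ as in the corresponding factor of \eqref{product}. So both sides have the same cardinality.

\emph{Step 3: the groups $U_{\gamma,x+}$.} Let $B\supset T$ be any Borel subgroup, let $U^-$ be the opposite unipotent radical, and take the alcove at $x$ in the direction of $B$. Let $u\in U^-\cap I^+$. The group $K\cap uBu^{-1}$ contains a lift $A'$ as in Step 1. As $u^{-1}A'u\subset B$ fixes $x$, we have $A'\subset AI^+$, hence $A'\subset AR$. By the Schur--Zassenhaus theorem, $A'=rAr^{-1}$ with $r\in R$. So $A$ fixes the point $r^{-1}uB$ of $I^+B/B=(U^-\cap I^+)B/B$, and this point must be $B$. By \eqref{product} we get $u\in R$. Varying $B$ gives all $U_{\gamma,x+}$.

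\emph{Step 4.} In a), an element of $\bar U_\gamma$ is induced by a topologically $p$-unipotent element of $K\cap Q$. This element lies in $I^+$, for the alcove in the direction of the Borel subgroup $TU_\gamma R_u(Q)$. By \eqref{product}, $K\cap U_{\gamma,x}$ maps onto $\bar U_\gamma$, and Step 3 gives a).

In b), Step 1 provides for each edge a useful element of $J_Q$ fixing it, and these elements lift the same element of $\BT$. By Lemma \ref{dickson}, either $J_Q\supset\Gamma^+$ or $J_Q$ fixes an edge. In the second case this edge is fixed by $A$, so it lies in the apartment. The elements attached to the other edges are distinct, and have the same image in the torus quotient of its stabilizer. Their ratios therefore exhaust $\bar U_\gamma$ or $\bar U_{-\gamma}$. Now apply a).
\end{proof}

\begin{proposition}\label{vertex}
Assume \eqref{P}, and that $K$ satisfies the transitivity condition. Then $x$ lies on a wall of each direction in $W_0\Delta_\mu$, so is a vertex, and $K\supset K_x^+$.
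\end{proposition}

\begin{proof}
Let $Q$ be of type $\alpha\in\Delta_\mu$. Since $(K\cap Q)^+$ is transitive on the ends of the tree, $x$ projects to a vertex. This gives the first claim. The image of $(K\cap Q)^+$ in $\Gamma$ is transitive and of order divisible by $p$. So $J_Q\supset\Gamma^+$, by Lemma \ref{dickson}. As $\Gamma^+$ is perfect, this remains true after intersecting $K$ with the parahoric subgroup.

Put $\nu_\alpha=(2\alpha)^\vee$ if $2\alpha$ is a root and the factor is not odd ramified, and $\nu_\alpha=\alpha^\vee$ otherwise. The image of $K\cap Q$ in the reductive quotient of the Levi contains the perfect group generated by the root subgroups. This group is ${\rm SL}_2(q)$, ${\rm PSL}_2(q)$, ${\rm SU}_3(q)$ or ${\rm PSU}_3(q)$, and it contains $\nu_\alpha(\zeta)$. By Schur--Zassenhaus, the image of $K\cap Q$ in the Levi quotient contains a conjugate of $\nu_\alpha(\zeta)$. By transitivity, $\nu_\alpha$ is present.

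Choose one $\alpha$ in each simple factor and let $\nu$ be the sum of the $\nu_\alpha$. Then $c(\nu)\leq2$, or $c(\nu)\leq4$ if there is an odd ramified factor. So Proposition \ref{toral} applies, and its part a) gives $U_{\gamma,x}\subset K$ for $\gamma\in W_0\alpha$.

Let $\gamma$ be any other non-divisible root with $\bar U_\gamma\neq1$. It lies in the plane of two orthogonal roots $\alpha_1,\alpha_2\in W_0\alpha$, and $\langle\bar\gamma,w\nu\rangle\in\{1,2\}$ for some $w$. If $\bar\gamma=\pm\alpha_1\pm\alpha_2$, then $\bar U_\gamma$ is generated by commutators of the $\bar U_{\pm\alpha_i}$, so $U_{\gamma,x}\subset K$. Otherwise the value $1$ occurs, or the factor is odd ramified and $p\geq13$. Then Proposition \ref{toral} b) gives one of the groups $U_{\pm\gamma,x}$. The product of the reflections in $\alpha_1$ and $\alpha_2$ is represented in $K$ and interchanges these two groups. So $K$ contains both.
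\end{proof}

\section{Proof of Theorems \ref{main2} and \ref{main3}}\label{s:proof23}

\begin{proof}[Proof of Theorem \ref{main2}]
Part a) follows from Propositions \ref{transitive} and \ref{vertex}.

In b), the only fixed point of $K_x^+$ is $x$, so $K_1$ fixes $x$. Let $\CY$ be a smooth model of $\Sh_{K_1}$. Each Borel subgroup $B$ contains a torus $T$ whose apartment contains $x$, and we regard $\epsilon$ as taking values in $T$. Then \eqref{inertia} gives
\begin{equation}\label{inertia2}
I_\eta\subset\epsilon(I_L)\cdot K_x^+ .
\end{equation}
The pairs $(B,T)$ form finitely many $K_x^+$-orbits, and a single orbit if $x$ is special. So for $L$ large, all the $I_\eta$ lie in $K$. By purity, the normalization of $\CY$ in $\Sh_K\otimes L$ is then \'etale over $\CY$, and is a smooth model.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Here $\epsilon(I_L)=N_\mu(O_E^\times)$. By Lemma \ref{exist} a) and Proposition \ref{tubes} c), this group lies in the image of every $K\cap B$. On $\BZ_p^\times$, the map $N_\mu$ is the sum $\nu$ of the conjugates of $\mu$ under the embeddings of $E$. Thus $\nu$ is present and non-trivial in each factor, and $6c(\nu)\leq p-1$.

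Let $x_0$ be fixed by $K$. By Proposition \ref{toral}, $K$ contains all $U_{\gamma,x_0+}$, and one of $U_{\pm\gamma,x_0}$ for each $\gamma$. Choose a positive system for the reductive quotient at $x_0$ which maximizes the number of positive $\gamma$ with $U_{\gamma,x_0}\subset K$. Every simple root has this property, since otherwise the reflection in it would increase the number. Taking commutators, we get it for all positive roots. This says that $K\supset K_x^+$ for $x$ in an alcove adjacent to $x_0$.

If $G$ is split, then $\nu=\mu$. Every coroot $\gamma^\vee$ has the form $w\mu-s_\gamma w\mu$, so $K$ contains all $\gamma^\vee(\zeta)$, and hence $K_x^{\scn}$. Taking $B$ in the direction of the alcove, we see that $K$ also contains $\mu(\BZ_p^\times)$. For ${\rm GSp}_{2g}$, these groups generate an Iwahori subgroup, so the compact group $K$ is parahoric.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{s:proof1}

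If $x$ is hyperspecial, then $\hat\CS$ is smooth, and sufficiency follows from Theorem \ref{main2} b). Conversely, let $\Sh_K$ have potentially good reduction. By Theorem \ref{main2} we have $K\supset K_x^+$, and we may replace $K$ by $K\cap K^\circ$. It remains to show that $x$ is hyperspecial.

Suppose that it is not hyperspecial in the factor $G_1$ of $G^a$. The roots in $\Delta_\mu$ are long. By Proposition \ref{vertex}, the enhanced Tits datum of this factor, in the sense of \cite[\S5.2]{HPR}, is $(B_n,\omega_1^\vee,\{n\})$ or $(C_n,\omega_n^\vee,\{i\})$ with $0<i<n$. Let $\BM_1$ be its local model, of relative dimension $d_1$. Put $h=n$ in the first case and $h=2$ in the second, and put $r=2h-1$.

\begin{lemma}\label{cases}
a) The special fiber of $\BM_1$ has a dense orbit and one orbit $\Sigma_1$ of codimension $r$. All other orbits have larger codimension. Along $\Sigma_1$, the scheme $\BM_1$ is \'etale locally the product of an affine space and the hypersurface $u_1v_1+\dots+u_hv_h=p$.

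b) The elements of ${}^x\!\Adm$ for $G_1$ of length $>d_1-h$ are straight.

c) The double coset of $\Sigma_1$ contains an element whose Newton point has $\langle2\rho,\nu\rangle=d_1-r$.
\end{lemma}

\begin{proof}
\emph{The case $B_n$.} Here $\BM_1$ is a quadric with one singular point in its special fiber \cite[\S12.7]{HPR}, which gives a). This case is of Coxeter type \cite{GH}: the basic elements of ${}^x\!\Adm$ are $\tau$ and $s_ns_{n-1}\cdots s_j\tau$ with $j\geq2$, and the others are straight. This gives b).

\emph{The case $C_n$.} The lattice is $\Lambda'\oplus\Lambda''$, where the form is perfect on $\Lambda'$ and $p$ times a perfect form on $\Lambda''$. The local model is the naive one \cite{Go}. An orbit is determined by the excess $j$ of $\dim(\CF\cap\Lambda''_k)$ over $\frac12{\rm rk}\,\Lambda''$. A transversal slice is given by the $2j\times2j$ matrices $X$ with $X^*X=XX^*=-p$, for the symplectic adjoint. It has relative dimension $j(2j+1)$, and for $j=1$ its equation is $\det X=-p$. This gives a). The dense orbit is an affine bundle over a product of two Lagrangian Grassmannians. So there are two elements of length $d_1-1$, each the product of a translation and the reflection in a long root, comp.~\cite[\S8.7]{HPR}. Their Newton point $(\frac12,\dots,\frac12,0)$ has $\langle2\rho,\nu\rangle=d_1-1$. The element of length $d_1$ is a translation. This gives b).

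For c), choose a short root $\gamma$ with no wall through $x$, and $\lambda\in W_0\mu$ with $\langle\gamma,\lambda\rangle=1$. There is an affine reflection $s$ of direction $\gamma$ with $st^\lambda<t^\lambda$. The Newton point of $st^\lambda$ is $0$, resp.~$(\frac12,\dots,\frac12,0,0)$, and has $\langle2\rho,\nu\rangle=d_1-r$. So its orbit has codimension at most $r$. It is not the dense orbit, since the linear part of $s$ does not come from $W_x$.
\end{proof}

Let $d=\dim\Sh_K$. Let $N\subset\CS_s$ be the locally closed set on which the Newton point satisfies $\langle2\rho,\nu\rangle=d_1-r$ in the factor $G_1$, and is ordinary in the other factors of $G^a$. By Theorem \ref{known} e) and Lemma \ref{cases}, we have $\dim N\leq d-h$, and $\CS$ is smooth along $N$ outside the locus $\Sigma\subset N$ lying over $\Sigma_1$. By Theorem \ref{known} d) and Lemma \ref{cases} c), $\Sigma$ is non-empty. It is the subset of a Kottwitz--Rapoport stratum on which $\langle2\rho,\nu\rangle$ is maximal. So it is open in that stratum, and has dimension $d-r$.

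By the Picard--Lefschetz theory, the nearby cycles on $N$ fit in a triangle
\[
\BQ_\ell\to R\Psi\BQ_\ell\to\BQ_{\ell,\Sigma}(-h)[-r].
\]
The last local system is constant because it comes from an equivariant local system on an orbit with connected stabilizers. Since $2d-r+1>2\dim N$, we obtain a surjection
\[
H_c^{2d-r}(N,R\Psi\BQ_\ell)\to H_c^{2d-2r}(\Sigma,\BQ_\ell)(-h).
\]
The target is non-zero and of weight $2d-r+1$.

Now let $\CY$ be a smooth model of $\Sh_K$, and let $\CZ\to\CY\times\CS$ be as in Lemma \ref{graph}. By Lemma \ref{newton}, the preimage of $N$ in $\CZ_s$ is also the preimage of a locally closed subset $N'\subset\CY_s$. Nearby cycles commute with proper push-forward, and $\Sh_K\to\Sh_{K^\circ}$ is finite \'etale. Hence $H^i_c(N,R\Psi\BQ_\ell)$ is a direct summand of $H^i_c(N',R\Psi\BQ_\ell)=H_c^i(N',\BQ_\ell)$, compatibly with Frobenius. By Deligne's theorem, its weights are at most $i$. For $i=2d-r$ this is a contradiction.\qed

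\section{Proof of Theorem \ref{main4}}\label{s:proof4}

If $x$ is hyperspecial or exotic in each factor, then $\hat\CS$ is smooth by \cite[Thm.~1.2]{HPR}. Sufficiency follows from \eqref{inertia2} and purity.

Conversely, let $\CY$ be a smooth model over $L$, and let $x$ be fixed by $K$. As before we make the residue field algebraically closed. The abelian scheme $\CA$ extends in codimension one by Lemma \ref{graph}. Since $e\leq p-1$, it extends to $\CY$ by \cite[Cor.~5]{VZ}, comp.~\cite[\S3.2]{HPR}. We obtain a proper surjective morphism $\CY\to\hat\CS\otimes O_L$.

We write $\BM$ for its base change to $O_L$, and $\tau\in\BM_s$ for the closed Iwahori orbit. By Theorem \ref{known}, some \'etale neighborhood $\mathcal U$ of $\tau$ is also \'etale over $\hat\CS\otimes O_L$. By pull-back we get a proper surjection $f:\CY'\to\mathcal U$, finite \'etale on the generic fiber, with $\CY'$ smooth. The next lemma is related to the characterization of special facets in \cite{Ri16}.

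\begin{lemma}\label{special}
On $\BM_s$ we have $R^i\Psi\BQ_\ell=0$ for odd $i$. The point $x$ is special over $\breve\BQ_p$.
\end{lemma}

\begin{proof}
On $\mathcal U_s$, the perverse sheaf $R\Psi\BQ_\ell[d]$ is a direct summand of $Rf_*\BQ_\ell[d]$. By the decomposition theorem, it is a sum of intersection complexes. The decomposition by supports is canonical, and the translates of $\mathcal U_s$ cover $\BM_s$. So $R\Psi\BQ_\ell[d]$ is a sum of intersection complexes ${\rm IC}_w$ of Schubert varieties. The generic fiber of $\BM$ has no odd cohomology, so $\ell(w)\equiv d\bmod2$ for each summand. The first claim follows from parity vanishing for the stalks of ${\rm IC}_w$ \cite[\S1]{Zhu}. In particular, every stalk has positive Euler characteristic.

Let $\mathbb G_m$ act on $\BM$ through a regular cocharacter of a maximal $\breve\BQ_p$-split torus. The stalk at a fixed point has the same Euler characteristic as the hyperbolic localization there, and hyperbolic localization commutes with nearby cycles \cite[Thm.~3.3]{Ri19}. So every fixed point of $\BM_s$ is the reduction of a fixed point of the generic fiber, and is therefore represented by a translation. Thus the linear part of every admissible element comes from $W_x$.

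The element $\tau s$ is admissible for each simple affine reflection $s$. Otherwise, in the factor containing $s$, the non-trivial translations $t^{\lambda-\lambda'}$ with $\lambda,\lambda'$ conjugate to $\mu$ would lie in a finite group. Hence $W_x$ maps onto the finite Weyl group.
\end{proof}

It follows that $G^a$ is quasi-split \cite[Lem.~6.1]{Zhu}. Also, $\BM_s$ is a normal Schubert variety, so we may assume $\mathcal U_s$ irreducible.

\begin{lemma}\label{selfdual}
In an odd ramified factor, $x$ does not correspond to a selfdual lattice.
\end{lemma}

\begin{proof}
Suppose that it does. As $e=2$, we can regard this lattice $\Lambda$ as a module over $O_L=\breve\BZ_p[\pi]$, with $\pi^2=p$. The local model carries a subbundle $\CF\subset\Lambda\otimes_{\breve\BZ_p}\CO$ stable under $\Theta=\pi\otimes1$. The rank of $\Theta$ on $\CF$ takes both values $0$ and $1$ on orbits of the special fiber \cite[\S\S2.4, 3]{PR09}. On the generic fiber, $\CF$ is the sum of the eigenspaces $\CF_\pm$ for $\pm\pi$.

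The two eigenlattices in $\Lambda\otimes O_L$ are dual up to a scalar, and $\CF_-$ is the annihilator of $\CF_+$. We get an isomorphism $\det\CF\simeq(\det\CF_+)^2$ on the generic fiber. At each $O_L$-point, with lattice $F$ and eigenlattices $F_\pm\subset F$, it identifies $\det(F_+\oplus F_-)$ with $(\det F_+)^2$.

Extend $\det\CF_+$ to a line bundle $\mathcal L$ on the regular scheme $\CY'$. Let $D$ be a component of $\CY'_s$ mapping onto $\mathcal U_s$. Near $D$ we have $\det\CF=\pi^c\mathcal L^2$ for some $c$. So for all sections through $D$, the length of $F/(F_+\oplus F_-)$ is congruent to $c$ modulo $2$. Since $\Theta+\pi$ embeds this quotient in $F_+/\pi F_+$, the length is the rank of $\Theta$ on $F/\pi F$. Every closed point of $D$ lifts to a section, so both parities occur. This is a contradiction.
\end{proof}

At the remaining special vertices the reductive quotient of $G^{\scn}$ is simply connected. So Theorem \ref{main2} gives $K\supset K_x^{\scn}$. By Lemma \ref{exist} a) and Proposition \ref{tubes} c), we also get $K\supset\epsilon(I_L)$. By \cite[Thm.~1.2]{HPR}, it remains to prove that $\BM$ is smooth.

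By Theorem \ref{known} a), the $G(\BQ_p)$-torsor on a tube of $\hat\CS$ is pulled back from the admissible locus of a local Shimura datum. Lift this datum to a $z$-extension $\tilde G$. This does not change the admissible locus, and lifts the torsor. Its push-out to $\tilde G/G^{\scn}$ is geometrically trivial, since the flag variety of that group is a point. So the geometric monodromy on the tube lies in $K_x^{\scn}\subset K$. After enlarging $L$, shrinking $\mathcal U$ and passing to a component of $\CY'$, we may therefore assume that $f$ is birational.

By Lemma \ref{special} and the paving by Iwahori orbits, $H^3_c(\BM_s\setminus\tau,R\Psi\BQ_\ell)=0$. So the second cohomology of the generic fiber of $\BM$ maps onto $(R^2\Psi\BQ_\ell)_\tau=H^2(f^{-1}(\tau),\BQ_\ell)$. It is spanned by the classes of ample bundles on the simple factors of $\BM$, and these are trivial near $\tau$. Hence $H^2(f^{-1}(\tau),\BQ_\ell)=0$.

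If $f^{-1}(\tau)$ contained a curve, the complement of an affine open subset of $\CY'$ meeting the curve would be a Cartier divisor of positive degree on it. So $f$ is finite over $\tau$, and is an isomorphism there by normality. Thus $\BM$ is smooth at $\tau$, and by equivariance it is smooth everywhere.\qed

\section{Proof of Proposition \ref{icosa}}\label{s:icosa}

Let $X$ be a geometric component at hyperspecial level, of genus $g\geq2$, and let $X(3)\to X$ be its ${\rm SL}_2(\BF_9)$-cover. We use the description of the reduction in \cite[\S9]{Ca}. Let $s$ be the number of supersingular points of $X_s$. The curve $X_0(3)$ is \'etale of degree $10$ over $X$, and reduces to two copies of $X_s$ crossing at $s$ points. So $2g+s-2=10(g-1)$, that is, $s=8(g-1)$.

The components of the reduction of $X(3)$ are Igusa curves, indexed by the Borel subgroups $\bar B$ of ${\rm SL}_2(\BF_9)$. Up to a radicial map, each is a cyclic cover of $X_s$ on which $\bar B$ acts through $\BF_9^\times$. This cover is totally ramified at the supersingular points and \'etale elsewhere.

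A geometric component of $\Sh_K$ has the form $Y=X(3)/H$, with $H\simeq{\rm SL}_2(\BF_5)$ of index $6$. So $2g(Y)-2=6(2g-2)$. The normalizer of a Sylow $3$-subgroup of $H$ has order $12$, and equals $H\cap\bar B$ for some $\bar B$. Its image in $\BF_9^\times$ has index $2$. Hence the normal model of $Y$ has a component which is, up to a radicial map, a double cover of $X_s$ branched at $s$ points. Its geometric genus $g'$ satisfies
\[
2g'-2=2(2g-2)+8(g-1)=6(2g-2).
\]
So $g'=g(Y)$. The stable reduction of $Y$ has a component dominating this one. That component accounts for the whole genus, and therefore the stable reduction is smooth.\qed

\end{document}
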